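\documentclass[11pt]{article}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}

\title{Higher-dimensional Schr\"odinger maps and sphere products: collapse in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

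\begin{abstract}
The Schr\"odinger map (or Landau--Lifshitz) equation describes an ideal ferromagnet. Its finite-energy solutions are known to be able to blow up in dimension two. We prove that this happens in every dimension $d\ge3$: there are $C^\infty$ maps $\R^d\to\Sp^2$ of arbitrarily small energy whose evolution becomes discontinuous at one point in finite time.

The solutions are symmetric along products of spheres, like the collapsing vortex membranes of Khesin and Yang. They form a thin tube around a codimension 2 plane, and the complex width of the tube obeys, to leading order, the free Schr\"odinger equation. A quadratic solution of the latter vanishes at a single point of space-time. We show that this pinches the tube in the full equation.
\end{abstract}

\tableofcontents

\section{Introduction}

The Schr\"odinger map equation $\partial_tu=u\times\Delta u$ governs the magnetization $u:\R^d\to\Sp^2$ of an isotropic ferromagnet without damping. It is the Hamiltonian flow of the Dirichlet energy, which is critical for $d=2$ and supercritical for $d\ge3$. Smooth data have smooth solutions for a short time \cite{SSB,DW,McG}, and for all time if they are small in $\dot H^{d/2}$, $d\geq 2$ \cite{BIKT}. Whether large solutions can break down is an old question, cf.\ \cite{Di}.

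For $d=2$ singular solutions were found by Merle, Rapha\"el and Rodnianski \cite{MRR} and by Perelman \cite{Pe}; see \cite{JXYZ} for recent progress. Adding dummy variables to them gives singular solutions in higher dimensions, but of infinite energy. The self-similar solutions of \cite{DTZ,GSZ} have infinite energy as well. Finite-energy singularities in dimensions $3$ and $4$ were obtained in \cite{DiWa}, but for the parabolic equation with Gilbert damping. To our knowledge, it has remained open in every dimension $d\ge3$ whether a smooth finite-energy Schr\"odinger map $\R^d\to\Sp^2$ can become singular. Below we show that it can, see Theorem \ref{thm:main}.

\smallskip

A similar symmetry appears in the work of Khesin and Yang \cite{KY} on vortex membranes, that is, codimension 2 submanifolds moving by the binormal flow. They noticed that symmetry along products of spheres leaves only the two radii as variables, that the reduced dynamics has explicit solutions collapsing in finite time, and that such a collapse points to a singularity of the underlying field equation, in their case the Euler equation. We consider Schr\"odinger maps, which are not studied in \cite{KY}, with symmetry along the products $\Sp^1(a)\times\Sp^{d-3}(b)$. The collapsing quantity is different from theirs. Our membrane is a motionless plane surrounded by a tube of width $|\lambda|$, and the explicit collapse is
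$$
\lambda=b^2+2i(d-2)t ,
$$
a solution of the free Schr\"odinger equation along the membrane (Section \ref{sec:reduction}).

\smallskip

Most of the paper is devoted to passing from this model to a true solution. In Section \ref{sec:approx} we correct the model until it solves the equation to infinite order at the collapse time. In Section \ref{sec:exact} we remove the remaining error by solving backwards in time. No spectral information is needed there: the tube is almost conformal, and this alone limits the growth of perturbations to a power of $|t|$.

Several general ideas are taken from elsewhere. Slow motion along a family of static solutions goes back to Manton \cite{Ma}, and underlies the collapse of wave maps in \cite{RS}. A blow-up scale that depends on additional variables appears, for the heat equation, in \cite{CMR}. Solving backwards from the singular time is due to Merle \cite{Me}. Alternating inner and outer corrections were used in \cite{KST}, and matched expansions for planar Schr\"odinger maps in \cite{Pe}. Our bookkeeping with two weights is in the style of \cite{Hi}.

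\section{Schr\"odinger maps}

\subsection{The equation and its conformal defect}

\begin{definition}
A \emph{regular Schr\"odinger map} on a time interval $I$ is a solution $u:\R^d\times I\to\Sp^2\subset\R^3$ of
\begin{equation}\label{eq:SM}
\partial_tu=u\times\Delta u
\end{equation}
such that $u+e_3\in C(I;H^k(\R^d))$ for all $k$, where $e_3=(0,0,1)$.
\end{definition}

We use the following local theory \cite{SSB,DW,McG}. If $u_0+e_3\in H^k$ for all $k$, then there is a unique regular solution with $u(0)=u_0$ on an interval $[-T,T]$, where $T>0$ depends only on an upper bound for $\|\nabla u_0\|_{H^{[d/2]+1}}$. The same is true on flat tori.

\begin{definition}
The \emph{conformal defect} of a map $u:\R^d\to\Sp^2$ is the field of quadratic forms
$$
K(u)[X]=\sum_{j=1}^d(X\cdot\partial_ju)\,\big(X\cdot(u\times\partial_ju)\big),\qquad X\in\R^3 .
$$
We write $|K(u)|$ for the maximum of $|K(u)[X]|$ over unit vectors $X$.
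\end{definition}

\subsection{Reduction along sphere products}\label{sec:reduction}

Let $n=d-2\ge1$. Write $x=(z,y)\in\mathbb C\times\R^n$ and $s=|z|^2$. The group $SO(2)\times O(n)$ has orbits $\Sp^1(|z|)\times\Sp^{n-1}(|y|)$. We look for solutions of the form
\begin{equation}\label{eq:form}
u=\Pi\big(\mu(s,y,t),z^2\big),\qquad
\Pi(\mu,\zeta)=\frac{\big(2\mu\bar\zeta,\ |\zeta|^2-|\mu|^2\big)}{|\zeta|^2+|\mu|^2}\in\Sp^2\subset\mathbb C\times\R ,
\end{equation}
with a complex function $\mu$ radial in $y$. The dot product of complex vectors is bilinear throughout. Set
\begin{align*}
P&=i\partial_t+\Delta_y, &\cL\mu&=P\mu+4s\mu_{ss}-4\mu_s,\\
D&=s^2+|\mu|^2, &Q(\mu)&=\nabla_y\mu\cdot\nabla_y\mu+4\mu_s(s\mu_s-2\mu),\\
\cN(\mu)&=2\bar\mu\,Q(\mu)/D, &\cE(\mu)&=\cL\mu-\cN(\mu).
\end{align*}

\begin{proposition}\label{prop:reduce}
Wherever $D>0$, the map \eqref{eq:form} satisfies
\begin{gather}
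\partial_tu-u\times\Delta u=\frac{d}{d\epsilon}\Big|_{\epsilon=0}\Pi\big(\mu-i\epsilon\,\cE(\mu),z^2\big),\label{eq:reduce}\\
|K(u)|=\frac{2s^2|Q(\mu)|}{D^2},\qquad|\partial_tu|=\frac{2s|\mu_t|}{D},\qquad|\nabla u|\le C\,\frac{s|\nabla_x\mu|+s^{1/2}|\mu|}{D}.\label{eq:sizes}
\end{gather}
\end{proposition}

\begin{proof}
By continuity we may assume $z\ne0$. Then $w=\mu/z^2$ is the stereographic coordinate of $u$. In this coordinate the metric is $4|dw|^2/(1+|w|^2)^2$, the operator $u\times$ is multiplication by $i$, and $u\times\Delta u$ is represented by $i\big(\Delta w-2\bar w\,\nabla w\cdot\nabla w/(1+|w|^2)\big)$. Differentiating with $\partial_z$ and $\partial_{\bar z}$ one finds
\begin{equation}\label{eq:w}
(i\partial_t+\Delta)w=z^{-2}\cL\mu,\qquad\nabla w\cdot\nabla w=z^{-4}Q(\mu),\qquad\frac{\bar w}{1+|w|^2}=\frac{z^2\bar\mu}{D},
\end{equation}
which gives \eqref{eq:reduce}. The form $K(u)$ depends only on the tangential part of $X$. If the tangent plane is identified isometrically with $\mathbb C$, then $K(u)[X]=-\frac12{\rm Im}\big(\bar X^2\sum_j(\partial_ju)^2\big)$. Hence $|K(u)|=2|\nabla w\cdot\nabla w|/(1+|w|^2)^2$, and \eqref{eq:sizes} follows.
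\end{proof}

A constant $\mu=\lambda^2\neq0$ gives a static solution, concentrated in the tube $|z|\lesssim|\lambda|$ around the membrane $\{z=0\}$. Now let the width vary.

\begin{proposition}\label{prop:ansatz}
For a function $\Lambda(y,t)$ put $G=\nabla\Lambda\cdot\nabla\Lambda$ and $m=\Lambda^2+\frac12sG$. Then
\begin{equation}\label{eq:ansatz}
\cE(m)=2\Lambda\,P\Lambda+s\Big(\frac12PG-\frac{2\bar m\,q}{s^2+|m|^2}\Big),\qquad
q=2\Lambda\nabla\Lambda\cdot\nabla G-G^2+\frac s4\nabla G\cdot\nabla G .
\end{equation}
\end{proposition}

\begin{proof}
We have $P(\Lambda^2)=2\Lambda P\Lambda+2G$, $4m_s=2G$ and $m_{ss}=0$, so $\cL m=2\Lambda P\Lambda+\frac s2PG$. Also
$$
Q(m)=\big(2\Lambda\nabla\Lambda+\tfrac s2\nabla G\big)\cdot\big(2\Lambda\nabla\Lambda+\tfrac s2\nabla G\big)-2G\big(2\Lambda^2+\tfrac s2G\big)=sq.\qedhere
$$
\end{proof}

Thus the equation holds on the membrane when $P\Lambda=0$. For the rest of the paper we fix the following solution and its function $m$:
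\begin{equation}\label{eq:lambda}
\lambda=|y|^2+2int,\qquad\mu_0=\lambda^2+2s|y|^2 .
\end{equation}
The boundary $|z|=|\lambda|$ of the tube is swept out by the products $\Sp^1(a)\times\Sp^{n-1}(b)$ with $a^2=b^4+4n^2t^2$. Its waist closes up at $t=0$.

\subsection{Collapse of Schr\"odinger maps}

\begin{theorem}\label{thm:main}
For every $d\ge3$ there is a regular Schr\"odinger map $u$ on an interval $[-T,0)$ such that, as $t\uparrow0$,

$i)$ $c/|t|\le\|\nabla u(t)\|_{L^\infty}\le C/|t|$ for some constants $c,C>0$;

$ii)$ $u\big(|t|z,|t|^{1/2}y,t\big)\to\Pi\big((|y|^2-2in)^2,z^2\big)$ locally uniformly in $(z,y)$;

$iii)$ $u(t)$ converges in $C^\infty_{\rm loc}(\R^d\setminus\{0\})$ to a map that is constant outside a ball and has no limit at the origin.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $d\ge3$ and $0\le\gamma<d/2$. There are smooth data $u_0$, with $u_0+e_3$ in every $H^k$ and arbitrarily small in $H^\gamma$, whose solutions blow up in an arbitrarily short time. In particular, the energy can be arbitrarily small. Smooth Schr\"odinger maps also blow up on every flat $d$-torus, and with the target $\Sp^2$ replaced by any $\mathbb{CP}^N$.
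\end{corollary}

\begin{remark}
The exponent $d/2$ cannot be reached, by \cite{BIKT}. The mechanism needs the variable $y$: in the plane, equivariant solutions close to the same static map of degree two exist globally \cite{BPT}. We make no claim about the stability of the collapse.
\end{remark}

The theorem rests on two statements, proved in Sections \ref{sec:approx} and \ref{sec:exact}.

\begin{proposition}\label{prop:approx}
There is a smooth map $v:\R^d\times[-T_0,0)\to\Sp^2$, $0<T_0\le1$, equal to $-e_3$ outside a fixed ball, that has properties $i)$--$iii)$ and satisfies, uniformly in $x$:

{\rm(a)} each space-time derivative of $v$ is bounded by a multiple of some power of $1/|t|$;

{\rm(b)} $|K(v)|+|\partial_tv|\le C/|t|$;

{\rm(c)} $f:=\partial_tv-v\times\Delta v$ and each of its space-time derivatives are $O(|t|^N)$ for all $N$.
\end{proposition}

\begin{proposition}\label{prop:exact}
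Let $v:\R^d\times[-T_0,0)\to\Sp^2$ be smooth, equal to $-e_3$ outside a fixed ball, and satisfy {\rm(a)--(c)}. Then there is a regular Schr\"odinger map $u$ on some interval $[-T,0)$ with $\|u(t)-v(t)\|_{H^k}=O(|t|^N)$ for all $k$ and $N$. The same holds on flat tori.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
By the Sobolev embedding, properties $i)$--$iii)$ pass from $v$ to $u$. The rescaled solution $u(x/\epsilon,t/\epsilon^2)$ lives for time $\epsilon^2T$, and its initial value differs from $-e_3$ by $O(\epsilon^{d/2-\gamma})$ in $H^\gamma$. After the same rescaling $v$ is constant outside a small ball, so it can be placed on any flat torus. Finally, composition with the holomorphic, totally geodesic embedding $\Sp^2=\mathbb{CP}^1\subset\mathbb{CP}^N$ takes Schr\"odinger maps to Schr\"odinger maps.
\end{proof}

\section{The collapsing tube to all orders}\label{sec:approx}

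\subsection{Two scales and their symbols}

In this section $t\le0$ and $s\ge0$. Put
$$
\sigma^2=|y|^2-t,\qquad\rho^2=s+\sigma^2,\qquad\ell^2=s+\rho^4,\qquad\xi=\ell/\rho,\qquad\eta=\rho^2/\ell .
$$
Then $|\lambda|\approx\sigma^2$, $\rho=\xi\eta$ and $\ell=\xi^2\eta$. For $\rho\le1$ both $\xi$ and $\eta$ are bounded. Inside the tube $\xi\approx\rho$ and $\eta\approx1$, while for $s\ge\sigma^2$ we have $\xi\approx1$ and $\eta\approx\rho$. All functions are germs: they are smooth on some set $\{0<\rho<\rho_0\}$, up to $s=0$ and $t=0$, and estimates refer to $\rho\to0$.

\begin{definition}
A function $g(s,y,t)$ belongs to $\cA^{a,b}$ if, for all $i,\beta,j$,
$$
\partial_s^i\partial_y^\beta\partial_t^jg=O\big(\xi^a\eta^b\,\ell^{-2i}\rho^{-|\beta|-2j}\big).
$$
It belongs to $\cB^{a,b}$ if $g\in\cA^{a,b}$ and $g_s\in\cA^{a-2,b-2}$. We set $\cA^{\infty,b}=\bigcap_a\cA^{a,b}$.

A function $F(x,t)$, $x\in\R^N$, belongs to $\cT^p(\R^N)$ if $\partial_x^\beta\partial_t^jF=O\big((|x|^2-t)^{(p-|\beta|-2j)/2}\big)$ for all $\beta,j$. It is \emph{flat} if it lies in every $\cT^p$, and \emph{tempered} if each of its derivatives is bounded by some power of $|x|^2-t$.
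\end{definition}

The classes $\cA^{a,b}$ decrease in each index, and indices add under products. The operators $\partial_s$, $\nabla_y$, $\partial_t$ lower $(a,b)$ by $(4,2)$, $(1,1)$, $(2,2)$ respectively. Moreover,
$$
s\in\cA^{4,2},\qquad\lambda\in\cA^{2,2},\qquad\mu_0\in\cB^{4,4},\qquad\cA^{a+2,b}\subset\cB^{a,b}.
$$
As a function of $(x,t)$, an element of some $\cA^{a,b}$ is tempered, and an element of all of them is flat. In the region $s\ge\sigma^2$ the first index is irrelevant.

Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\chi_0=\chi(s/\sigma^2)$. If $c\in\cT^p(\R^n)$, then $\chi_0c\in\cB^{p,p}$.

\begin{definition}
A function $\mu$ is \emph{admissible} if $\mu-\mu_0\in\cB^{5,7/2}$.
\end{definition}

An admissible $\mu$ lies in $\cB^{4,7/2}$ and satisfies $D\ge c\ell^4$. Indeed, for $s\ge\rho^4$ we have $\ell^2\le2s$, while for $s\le\rho^4$ we have $\mu=\lambda^2+O(\rho^5)$ and $|\lambda|\approx\rho^2\approx\ell$. Hence $1/D\in\cA^{-8,-4}$. The same holds for $s^2+|\lambda|^4$ in place of $D$. Since $P\lambda=0$, formula \eqref{eq:ansatz} gives
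\begin{equation}\label{eq:start}
\cE(\mu_0)\in\cA^{4,2}.
\end{equation}
Primes below denote real-linear derivatives with respect to $\mu$.

\begin{lemma}\label{lem:calculus}
Let $\mu$ be admissible and $g\in\cB^{a,b}$ with $a\ge5$, $b\ge7/2$. Then $\cL g$ and $\cE'(\mu_0)g$ belong to $\cA^{a-2,b-2}$, and
\begin{align}
\cE(\mu+g)-\cE(\mu)-\cL g&\in\cA^{a-2,b+1},\label{eq:outerlin}\\
\cE(\mu+g)-\cE(\mu)-\cE'(\mu_0)g&\in\cA^{a-1,b+1}.\label{eq:innerlin}
\end{align}
\end{lemma}

\begin{proof}
The claim on $\cL g$ follows from the definition of $\cB^{a,b}$. The bilinear form of $Q$ is
$$
Q(g,\tilde g)=\nabla_yg\cdot\nabla_y\tilde g+4sg_s\tilde g_s-4g_s\tilde g-4g\tilde g_s ,
$$
and it maps $\cB^{a,b}\times\cB^{a',b'}$ to $\cA^{a+a'-2,\,b+b'-2}$. In particular $Q(\mu)\in\cA^{6,5}$. Adding indices in
\begin{equation}\label{eq:Nprime}
\cN'(\mu)g=\frac{2\bar g\,Q(\mu)}D+\frac{4\bar\mu\,Q(\mu,g)}D-\frac{4\bar\mu\,Q(\mu)\,{\rm Re}(\bar\mu g)}{D^2}
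\end{equation}
gives $\cN'(\mu)g\in\cA^{a-2,b+1}$. Differentiate once more, in a direction $\tilde g\in\cB^{5,7/2}$. This either replaces a factor $\mu\in\cB^{4,7/2}$ by $\tilde g$, or produces an extra factor ${\rm Re}(\bar\mu\tilde g)/D\in\cA^{1,3}$. So $\cN''(\mu)(g,\tilde g)\in\cA^{a-1,b+1}$. These bounds are uniform along segments of admissible functions, and the fundamental theorem of calculus gives \eqref{eq:outerlin} and \eqref{eq:innerlin}.
\end{proof}

Both kinds of corrections will use the next fact, which is proved in the Appendix.

\begin{lemma}\label{lem:free}
Let $p>0$ be a non-integer and $F\in\cT^{p-2}(\R^N)$. Then $(i\partial_t+\Delta)W=F$ near the origin for some $W\in\cT^p(\R^N)$. If a rotation of $\R^N$ multiplies $F$ by a constant, then it multiplies $W$ by the same constant.
\end{lemma}

\subsection{Corrections near the membrane}

\begin{lemma}\label{lem:inner}
Let $\mu$ be admissible and $E=\cE(\mu)\in\cA^{a,b}$, where $b\ge3/2$, $a\ge\max(3,b)$, and neither $a$ nor $a-b$ is an integer. Then there is $g\in\cB^{a+2,b+2}$ with $\cE(\mu+g)\in\cA^{a+1,b}$.
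\end{lemma}

\begin{proof}
By \eqref{eq:innerlin}, it suffices to achieve $\cE'(\mu_0)g+E\in\cA^{a+1,b}$. We combine a change of the profile of the tube with a change of its width.

\smallskip
\emph{Step 1: the profile.} Let $g_1\in\cA^{a+4,b+2}$. By \eqref{eq:Nprime}, the terms of $\cE'(\mu_0)g_1$ in which $g_1$ is not differentiated in $s$ lie in $\cA^{a+2,b}$. Since $\mu_0-s\partial_s\mu_0=\lambda^2$, the remaining terms are
$$
4s\,\partial_s^2g_1-4\,\partial_sg_1+\frac{16\bar\mu_0\lambda^2}{s^2+|\mu_0|^2}\,\partial_sg_1 .
$$
As $\mu_0-\lambda^2\in\cA^{6,4}$, replacing $\mu_0$ by $\lambda^2$ changes the last coefficient by an element of $\cA^{2,0}$. In the variable $\theta=s/|\lambda|^2$ we obtain
\begin{equation}\label{eq:profile}
\cE'(\mu_0)g_1-\cM g_1\in\cA^{a+2,b},\qquad
\cM=\frac4{|\lambda|^2\omega}\,\partial_\theta\big(\theta\omega\,\partial_\theta\,\cdot\,\big),\qquad\omega=\frac{\theta^2}{(1+\theta^2)^2},
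\end{equation}
because $(\theta\omega)'/\omega=-1+4/(1+\theta^2)$.

\smallskip
\emph{Step 2: the width.} For $\nu\in\cT^a(\R^n)$ put $g_2=\chi_0\,(2\lambda\nu+s\nabla\lambda\cdot\nabla\nu)\in\cB^{a+2,a+2}$. We claim that
\begin{equation}\label{eq:width}
\cE'(\mu_0)g_2-2\chi_0\lambda\,P\nu\in\cA^{a+2,a}.
\end{equation}
Both terms lie in $\cA^{a,a}$, which is enough in the region $s\ge\sigma^2$. For $s\le\sigma^2$, the function $g_2$ is the derivative of $m$ along $\Lambda=\lambda+\epsilon\nu$ at $\epsilon=0$, so we differentiate \eqref{eq:ansatz}. Its first term gives $2\lambda P\nu$. In this region the derivatives of $m$ and $q$ obey the bounds of $\cA^{a+2,a+2}$, and that of $PG$ obeys those of $\cA^{a-2,a-2}$. Hence the derivative of the bracket in \eqref{eq:ansatz} has indices $(a-2,a-2)$, and multiplication by $s$ gives \eqref{eq:width}.

\smallskip
\emph{Step 3: solving.} Put $p=a-b>0$. Let $\cI^{a,p}$ consist of the functions of $(\theta,y,t)$, $\theta\ge0$, with
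$$
\partial_\theta^i\partial_y^\beta\partial_t^jF=O\big(\sigma^{a-|\beta|-2j}(1+\theta)^{p/2-i}\big).
$$
For $s\le2\sigma^2$ we have $\rho\approx\sigma$ and $\ell\approx\sigma^2(1+\theta)^{1/2}$, so $\xi^a\eta^b\approx\sigma^a(1+\theta)^{p/2}$. Also $|\lambda|^{\pm2}\in\cT^{\pm4}(\R^n)$, and $s\partial_s=\theta\partial_\theta$ preserves all our estimates. By the chain rule, $\cI^{a,p}$ and $\cA^{a,a-p}$ therefore agree in this region. In particular $\chi_0E\in\cI^{a,p}$. Define
$$
c=0\quad\text{if }p>2,\qquad\qquad c=\frac{\int_0^\infty\omega\,\chi_0E\,d\theta}{\int_0^\infty\omega\,d\theta}\quad\text{if }p<2 .
$$
Since $\omega\sim\theta^{-2}$ at infinity, $c\in\cT^a(\R^n)$. Hence $\tilde E=\chi_0E-c\in\cI^{a,p}$. The equation $\cM F=-\tilde E$ is solved by
$$
\partial_\theta F=-\frac{|\lambda|^2}{4\theta\omega}\int_0^\theta\omega\tilde E\,d\theta',\qquad F|_{\theta=0}=0 .
$$
The substitution $\theta'=\tau\theta$ shows that $F$ is smooth at $\theta=0$, with the required bounds for $\theta\le1$. For $\theta\ge1$ the integral is $O(\sigma^a\theta^{p/2-1})$, with the corresponding bounds on its derivatives. This is immediate if $p>2$. If $p<2$, the integral equals $-\int_\theta^\infty\omega\tilde E$ by the choice of $c$. Since $1/(\theta\omega)\sim\theta$, we get $F\in\cI^{a+4,p+2}$, and so $g_1:=\chi_0F\in\cA^{a+4,b+2}$.

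Next, Lemma \ref{lem:free} provides $\nu\in\cT^a(\R^n)$ with $2\lambda P\nu=-c$. As $a\ge b$, the sum $g=g_1+g_2$ lies in $\cB^{a+2,b+2}$. By \eqref{eq:profile} and \eqref{eq:width}, modulo $\cA^{a+2,b}$,
$$
\cE'(\mu_0)g+E\equiv\cM(\chi_0F)-\chi_0c+E=[\cM,\chi_0]F+(1-\chi_0^2)E .
$$
The right-hand side lies in $\cA^{a,b}$ and is supported in $s\ge\sigma^2$. So it lies in $\cA^{\infty,b}$.
\end{proof}

\subsection{Corrections away from the membrane}

\begin{lemma}\label{lem:outer}
Let $\mu$ be admissible and $E=\cE(\mu)\in\cA^{\infty,b}$, where $b\ge3/2$ is not an integer. Then there is $g\in\cB^{b+4,b+2}$ with $\cE(\mu+g)\in\cA^{b+2,b+3}$.
\end{lemma}

\begin{proof}
Write $E=E_1+E_2$ with $E_2=\chi(s/\rho^4)E$. On the support of $E_2$ we have $\eta\approx1$, so $E_2$ lies in every $\cA^{a',b'}$. On the support of $E_1$ we have $|z|\approx\ell=\xi\rho$. There a derivative in $z$, or a division by $z$, costs a factor $C\xi^{-1}\rho^{-1}$, and $\eta^b=\xi^{-b}\rho^b$. All negative powers of $\xi$ are absorbed, since $E_1\in\cA^{\infty,b}$. Therefore $E_1/z^2\in\cT^{b-2}(\R^d)$.

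By Lemma \ref{lem:free} there is $W\in\cT^b(\R^d)$ with
$$
(i\partial_t+\Delta)W=-E_1/z^2,\qquad W(e^{i\varphi}z,y,t)=e^{-2i\varphi}W(z,y,t).
$$
For real $z=r$, the function $W$ is even in $r$ and vanishes at $r=0$. So it equals $sV(s,y,t)$ with $V$ smooth, and
$$
\partial_s^i\partial_y^\beta\partial_t^jV=O(\rho^{b-2-2i-|\beta|-2j}).
$$
For $s\ge\sigma^2$ this bound is immediate. For $s\le\sigma^2$ it follows by iterating the identity $r^{-1}\phi'(r)=\int_0^1\phi''(\tau r)\,d\tau$ for even functions $\phi$. Thus $V\in\cA^{b-2,b-2}$, and
$$
g:=z^2W=s^2V\in\cA^{b+6,b+2}\subset\cB^{b+4,b+2}.
$$
By \eqref{eq:w} we have $\cL g=-E_1$, and \eqref{eq:outerlin} completes the proof.
\end{proof}

\begin{proposition}\label{prop:flat}
There is an admissible $\mu$ such that $\cE(\mu)$ is flat.
\end{proposition}

\begin{proof}
We first recall asymptotic summation. If $g_j\in\cB^{a+j,b}$ for $j\ge0$, there is $g$ with $g-\sum_{j<J}g_j\in\cB^{a+J,b}$ for every $J$. Indeed, take $g=\sum\chi(\xi/\epsilon_j)g_j$. The cutoffs are uniformly bounded in $\cA^{0,0}$ and supported in $\rho\le\xi\le2\epsilon_j$. So one can choose $\epsilon_j\downarrow0$ such that the $j$th term is globally defined, with its first $j$ seminorms in $\cA^{a+j-1,b}$ at most $2^{-j}$. Since $(1-\chi(\xi/\epsilon_j))g_j\in\cA^{\infty,b}$, we get $g-\sum_{j<J+3}g_j\in\cA^{a+J+2,b}\subset\cB^{a+J,b}$, which proves the claim. With the cutoffs $\chi(\rho/\epsilon_j)$ one sums terms $g_j\in\cB^{a+j,b+j}$ in the same way.

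Put $b_k=k+3/2$, $a_0=15/4$, and $a_k=b_k+3/4$ for $k\ge1$. Suppose that $\mu_k$ is admissible and $\cE(\mu_k)\in\cA^{a_k,b_k}$. For $k=0$ this holds by \eqref{eq:start}. Apply Lemma \ref{lem:inner} with $b=b_k$ and $a=a_k,a_k+1,\dots$, and sum the corrections. By Lemma \ref{lem:calculus}, the error of the resulting function lies in $\cA^{\infty,b_k}$. Now Lemma \ref{lem:outer} gives an admissible $\mu_{k+1}$ with
$$
\cE(\mu_{k+1})\in\cA^{b_k+2,b_k+3}\subset\cA^{a_{k+1},b_{k+1}},\qquad\mu_{k+1}-\mu_k\in\cB^{4+k,\,7/2+k}.
$$
A second summation yields $\mu$ with $\mu-\mu_k\in\cB^{4+k,\,7/2+k}$ for all $k$. It is admissible, as one sees by taking $k=1$. By Lemma \ref{lem:calculus}, $\cE(\mu)\in\cA^{k,k}$ for every $k$.
\end{proof}

\subsection{Closing up the tube}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Let $\mu$ be as in Proposition \ref{prop:flat}, and let $U=\Pi(\mu,z^2)$ on a set $\{0<\rho<\rho_0\}$ where $D\geq c\ell^4$. The map $U$ is tempered, and $\partial_tU-U\times\Delta U$ is flat by \eqref{eq:reduce}. We have
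$$
Q(\mu)\in\cA^{6,5},\quad\mu_t\in\cA^{2,3/2},\quad\nabla_x\mu=O(\xi^3\eta^{5/2}),\quad s\le\xi^4\eta^2,\quad 1/D=O(\xi^{-8}\eta^{-4}).
$$
So \eqref{eq:sizes} gives
\begin{equation}\label{eq:Ubounds}
|K(U)|+|\partial_tU|+|\nabla U|\le C\xi^{-2}\eta^{-1/2}\le C\rho^{-2}\le C/|t| .
\end{equation}

At the points $(|t|z,|t|^{1/2}y,t)$, with $(z,y)$ bounded, $\mu=t^2(|y|^2-2in)^2+O(|t|^{5/2})$. This proves $ii)$ for $U$. The limit is not constant in $z$, which gives the lower bound in $i)$. At $t=0$ we have $U=-e_3$ on $\{z=0\}$. On $\{y=0\}$ we have $\mu=O(|z|^{7/2})$, so $U\to e_3$ as $z\to0$. Thus $U(\cdot,0)$ has no limit at the origin.

To obtain a map of finite energy, fix $0<\tau<\min(1,\rho_0^2/3)$, put $\kappa=\chi(|x|^2/\tau)$, and define
$$
\tilde U(x,t)=U\big(\kappa x,\ \kappa t-(1-\kappa)\tau\big),\qquad x\in\R^d,\quad-\tau\le t\le0 .
$$
The argument of $U$ is the singular point only if $(x,t)=(0,0)$, so $\tilde U$ is smooth elsewhere. It coincides with $U$ for $|x|^2\le\tau$, and equals $U(0,-\tau)=-e_3$ for $|x|^2\ge2\tau$.

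It remains to make the error vanish to infinite order on all of $\{t=0\}$. For $x\ne0$ let $\sum U_j(x)t^j/j!$ be the formal solution of \eqref{eq:SM} with $U_0=\tilde U(\cdot,0)$:
$$
U_{j+1}=\sum_{i=0}^j\binom ji\,U_i\times\Delta U_{j-i}.
$$
This formal series has unit length. The functions $\partial_t^j\tilde U(\cdot,0)$ obey the same recursion, up to terms vanishing to infinite order at $x=0$, and their derivatives are bounded by powers of $|x|$. By induction, $U_j-\partial_t^j\tilde U(\cdot,0)$ vanishes to infinite order at $x=0$. It therefore extends to a smooth function supported in $|x|^2\le2\tau$. By Borel's lemma these are the derivatives $\partial_t^jg(\cdot,0)$ of a smooth function $g(x,t)$, supported in the same ball. This $g$ is flat at the origin and vanishes at $t=0$.

For small $T_0$ set $v=(\tilde U+g)/|\tilde U+g|$ on $[-T_0,0]$. Near the origin $v-U$ is flat, and away from it $v$ is smooth up to $t=0$. Hence (a), (b) and $i)$--$iii)$ follow from the properties of $U$. The error $f$ is flat at the origin, so it is smooth on $\R^d\times[-T_0,0]$. For $x\ne0$ the Taylor series of $v$ in $t$ is the formal solution. So all derivatives of $f$ vanish at $t=0$, which is (c).
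\end{proof}

\begin{remark}
If the solutions $W$ and $\nu$ are taken from Lemma \ref{lem:free}, every step above respects the action of $SO(2)\times O(n)$. By uniqueness, so does the construction in the next section.
\end{remark}

\section{From approximate to exact solutions}\label{sec:exact}

\subsection{Perturbations and the conformal defect}

Near the waist $|\nabla v|^2$ has size $t^{-2}$. A Gronwall argument with this coefficient would lose a factor $\exp(C/|t|)$. The following identity shows that only the conformal defect, of size $1/|t|$, matters.

\begin{lemma}\label{lem:identity}
Let $u:\R^d\to\Sp^2$ be smooth with bounded derivatives, let $X\in H^2(\R^d;\R^3)$, and put $\phi=X\cdot u$. Then
$$
\int X\cdot(u\times\Delta X)=-\int K(u)[X]+\int X\cdot\Big(2\sum_j\partial_j\phi\;u\times\partial_ju+\phi\,u\times\Delta u\Big).
$$
\end{lemma}

\begin{proof}
Integration by parts turns the left-hand side into $-\sum_j\int(X\times\partial_ju)\cdot\partial_jX$. With $J_j=u\times\partial_ju$ we have
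$$
X\times\partial_ju=\phi J_j-(X\cdot J_j)\,u,\qquad u\cdot\partial_jX=\partial_j\phi-X\cdot\partial_ju .
$$
Substitute these, and integrate $\phi J_j\cdot\partial_jX$ by parts using $\sum\partial_jJ_j=u\times\Delta u$.
\end{proof}

Let $v$ satisfy (a)--(c), and let $u$ be a regular solution on $[t_1,t_2]\subset[-T_0,0)$ with $u(t_2)=v(t_2)$. The difference $h=u-v$ obeys
\begin{equation}\label{eq:h}
\partial_th=u\times\Delta h+h\times\Delta v-f,\qquad 2v\cdot h+|h|^2=0,\qquad h(t_2)=0 .
\end{equation}
We write $\|\cdot\|$ for the $L^2$ norm. The symbol $\varepsilon(t)$ stands for any quantity bounded by $C_N|t|^N$ for every $N$, with constants independent of $t_1$ and $t_2$.

\begin{lemma}\label{lem:apriori}
For every $j\ge1$ there is $M=M(j)$ with the following property. If $\|h(t)\|_{W^{j+1,\infty}}\le A|t|^M$ on $[t_1,t_2]$, then $\|h(t)\|_{H^{2j}}\le\varepsilon(t)$ there, with constants depending only on $v$, $j$ and $A$.
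\end{lemma}

\begin{proof}
Below, the exponents denoted by $m$ may change from line to line but depend only on $v$ and $j$. We choose $M$ larger than all of them. Then (a) and (b) give $|K(u)|\le C/|t|$ and $|\nabla u|+|\Delta u|\le C|t|^{-m}$, and Lemma \ref{lem:identity} yields
\begin{equation}\label{eq:basic}
\Big|\int X\cdot(u\times\Delta X)\Big|\le\frac C{|t|}\|X\|^2+C|t|^{-m}\,\|X\cdot u\|_{H^1}\|X\| .
\end{equation}
We shall use Gronwall's lemma in the following form:
\begin{equation}\label{eq:gronwall}
\text{if }\ |Y'|\le CY/|t|+\varepsilon(t)\ \text{ and }\ Y(t_2)\le\varepsilon(t_2),\quad\text{then }\ Y\le\varepsilon(t).
\end{equation}
It holds because the amplification from time $t'\ge t$ to time $t$ is at most $(t/t')^C$.

\smallskip
\emph{Step 1: the $L^2$ norm.} Since $h\cdot u=|h|^2/2$, we have $\|h\cdot u\|_{H^1}\le C|t|^M\|h\|$. Multiply the first equation in \eqref{eq:h} by $h$, and apply \eqref{eq:basic} and \eqref{eq:gronwall}. This gives $\|h\|\le\varepsilon(t)$.

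\smallskip
\emph{Step 2: time and space derivatives.} Give $\partial_x^\beta\partial_t^ih$ the weight $|\beta|+2i$. Repeated use of \eqref{eq:h} expresses a derivative of weight $k$ as a sum of two kinds of terms. The first kind are products of spatial derivatives of $h$ of total order at most $k$, with coefficients bounded by $C|t|^{-m}$. The second kind do not contain $h$, and are bounded by $\varepsilon(t)$ in $L^2\cap L^\infty$. Consequently a derivative of weight $k$ is bounded
\begin{equation}\label{eq:weights}
\begin{aligned}
&\text{in }L^\infty\text{ by }C|t|^{M-m}&&\text{ if }k\le j+1,\\
&\text{in }L^2\text{ by }C|t|^{-m}\|h\|_{H^k}+\varepsilon(t)&&\text{ if }k\le2j .
\end{aligned}
\end{equation}
For the second line, note that in each product all factors but one have order at most $j$.

Let $\Theta$ denote any quantity of the form $C|t|^{-m}\|h\|_{H^{2j-1}}+\varepsilon(t)$. Put $Z_i=\Delta^{j-i}\partial_t^ih$ for $0\le i\le j$, and $X=Z_j=\partial_t^jh$. Apply $\Delta^{j-i-1}\partial_t^i$ to the first equation in \eqref{eq:h} and $\Delta^{j-i}\partial_t^i$ to the second. We find that $Z_{i+1}-u\times Z_i$ and $u\cdot Z_i$ are at most quadratic in $h$, and contain only derivatives of weight at most $2j-1$. In each quadratic term one factor has weight at most $j+1$. So by \eqref{eq:weights} their $L^2$ norms are at most $\Theta$. Applying $\partial_t^j$ and $\nabla\partial_t^j$ to the second equation shows in the same way that $\|X\cdot u\|_{H^1}\le\Theta$. As $|Z_i|\le|u\times Z_i|+|u\cdot Z_i|$, we conclude that $\|Z_i\|\le\|X\|+\Theta$ for all $i$. In particular, $\|h\|_{H^{2j}}\le C\|X\|+\Theta$.

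By interpolation and Step 1, each $\Theta$ satisfies
$$
\Theta\le\tfrac12\|h\|_{H^{2j}}+C|t|^{-m}\|h\|+\varepsilon(t)\le\tfrac12\|h\|_{H^{2j}}+\varepsilon(t).
$$
Therefore
\begin{equation}\label{eq:control}
\|h\|_{H^{2j}}+\|Z_{j-1}\|+\Theta\le C\|X\|+\varepsilon(t).
\end{equation}

\smallskip
\emph{Step 3: the top order.} Differentiating \eqref{eq:h} $j$ times in $t$ gives
$$
\partial_tX=u\times\Delta X+X\times\Delta v+j\,\partial_tv\times Z_{j-1}+\sum_{i=1}^j\binom ji\,\partial_t^ih\times\Delta\partial_t^{j-i}h+R .
$$
Here $R$ consists of $-\partial_t^jf$ and of terms linear in $h$ of weight at most $2j-2$, so $\|R\|\le\Theta$. Multiply by $X$ and integrate. The first term is estimated by \eqref{eq:basic}, the second drops out, and the third is at most $C|t|^{-1}\|Z_{j-1}\|\,\|X\|$ by (b). In each term of the sum both factors have weight at most $2j$, and one has weight at most $j+1$. By \eqref{eq:weights} and the choice of $M$, the sum has $L^2$ norm at most $C\|h\|_{H^{2j}}+\varepsilon(t)$. Together with \eqref{eq:control} this gives
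$$
\Big|\frac d{dt}\|X\|\Big|\le\frac C{|t|}\|X\|+\varepsilon(t).
$$
Since $h(t_2)=0$, \eqref{eq:weights} gives $\|X(t_2)\|\le\varepsilon(t_2)$. The lemma now follows from \eqref{eq:gronwall} and \eqref{eq:control}.
\end{proof}

\subsection{Solving backwards from the collapse time}

\begin{proof}[Proof of Proposition \ref{prop:exact}]
Fix an integer $j_0>d/2+3$, so that $H^{2j-2}\subset W^{j+1,\infty}$ for all $j\ge j_0$, and let $M=M(j_0)$. For $t_2\in(-T,0)$ solve \eqref{eq:SM} backwards from $u(t_2)=v(t_2)$.

As long as $\|h\|_{W^{j_0+1,\infty}}\le|t|^M$, Lemma \ref{lem:apriori} gives $\|h\|_{H^{2j_0}}\le C|t|^{M+1}$, with $C$ independent of $t_2$. If $T$ is small, this improves the assumed bound by a factor $1/2$ on $[-T,t_2]$. It also allows the solution to be continued, by the local theory. So $u$ exists on $[-T,t_2]$, and $\|h\|_{H^{2j_0}}\le\varepsilon(t)$ there.

For $j>j_0$, the conclusion of Lemma \ref{lem:apriori} for $j-1$ implies its hypothesis for $j$, with $A$ independent of $t_2$. By induction, $\|h\|_{H^k}\le\varepsilon(t)$ on $[-T,t_2]$ for every $k$.

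Now let $t_2\uparrow0$. By \eqref{eq:h}, the time derivatives of $h$ are also bounded in every $H^k$, locally uniformly in $t<0$. The Arzel\`a--Ascoli theorem gives a subsequence converging in $C^\infty_{\rm loc}(\R^d\times[-T,0))$. The limit solves \eqref{eq:SM} and inherits all these bounds, so it is the required regular Schr\"odinger map. The argument is unchanged on a flat torus.
\end{proof}

\section{Appendix: The free Schr\"odinger equation for symbols}

Solving $(i\partial_t+\Delta)W=F$ backwards from $t=0$ would create oscillating tails. We avoid them by solving forwards, one dyadic scale at a time.

\begin{proof}[Proof of Lemma \ref{lem:free}]
Write $\rho^2=|x|^2-t$. After multiplying $F$ by a cutoff in $\rho$, a dyadic partition of unity in $\rho$ gives
$$
F(x,t)=\sum_{k\ge0}2^{-k(p-2)}F_k(2^kx,4^kt),
$$
where the $F_k$ are supported in $\{1/2\le\rho\le2\}$ and bounded in $C^\infty(\R^N\times(-\infty,0])$. Put
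$$
W_k(t)=-i\int_{-\infty}^te^{i(t-t')\Delta}F_k(t')\,dt',\qquad t\le0 .
$$
Then $(i\partial_t+\Delta)W_k=F_k$ and $W_k=0$ for $t\le-4$. The Schr\"odinger group preserves the Schwartz space, so all derivatives of $W_k$ are $O((1+\rho)^{-L})$ for every $L$, uniformly in $k$.

Let $R_k$ be the part of the Taylor series of $W_k$ at the origin formed by the monomials $x^\beta t^j$ with $|\beta|+2j<p$. Since $F_k$ vanishes near the origin, each parabolically homogeneous part of that series solves the free equation. Hence so does $R_k$. Taylor's formula for $\rho\le1$, and the decay of $W_k$ for $\rho\ge1$, give
$$
|\partial_x^\beta\partial_t^j(W_k-R_k)|\le C_{\beta,j}\,\rho^{-|\beta|-2j}\min\big(\rho^{\lceil p\rceil},\rho^{\lfloor p\rfloor}\big).
$$
As $\lfloor p\rfloor<p<\lceil p\rceil$, we have $\sum_k2^{-kp}\min\big((2^k\rho)^{\lceil p\rceil},(2^k\rho)^{\lfloor p\rfloor}\big)\le C\rho^p$. Therefore
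$$
W(x,t)=\sum_{k\ge0}2^{-kp}(W_k-R_k)(2^kx,4^kt)
$$
belongs to $\cT^p(\R^N)$ and solves the equation near the origin. Every step is linear and commutes with rotations, which proves the last assertion.
\end{proof}

\end{document}
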